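\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{propo}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rema}[lem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\title[De Giorgi's conjecture for measurable kernels]{De Giorgi's conjecture in dimension three for nonlocal operators with measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded solutions of $Lu=f(u)$ in $\R^n$, where $L$ is an integro-differential operator whose kernel is even, measurable, and comparable to $|z|^{-n-2s}$. The kernel need not be continuous, homogeneous, or radial, and no structure is imposed on $f$.

When $n=3$, we prove for every $s\in(0,1)$ that solutions which increase in one direction depend on only one variable. This is De Giorgi's conjecture for these operators in dimension three. The same conclusion holds for stable solutions when $n=2$, and when $n=3$ and $s=1/2$.

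For $s<1/2$ and every $n\geq2$, we show that a stable solution is one-dimensional as soon as one of its blow-downs is monotone, but not invariant, in some direction.
\end{abstract}

\maketitle

\section{Introduction}

We consider bounded entire solutions of
\begin{equation}\label{eq}
Lu=f(u)\quad\text{in }\R^n,\qquad
Lu(x)=\text{P.V.}\int_{\R^n}\{u(x)-u(y)\}K(x-y)\,dy.
\end{equation}
The kernel is a measurable function such that
\begin{equation}\label{ell}
K(-z)=K(z)\quad\text{and}\quad
\frac{\lambda}{|z|^{n+2s}}\leq K(z)\leq\frac{\Lambda}{|z|^{n+2s}}
\end{equation}
for some $s\in(0,1)$ and $0<\lambda\leq\Lambda$. This is the usual class of uniformly elliptic operators of order $2s$; see \cite{FR}. The fractional Laplacian corresponds to $K=c|z|^{-n-2s}$.

De Giorgi's conjecture asserts that, in low dimensions, a bounded solution which increases in one direction is a function of one variable. For the Laplacian it was proved in \cite{GG,BCN} when $n=2$, in \cite{AC,AAC} when $n=3$, and in \cite{Sa} for the Allen--Cahn equation when $n\leq8$, assuming limits $\pm1$ at infinity. Recent preprints remove this assumption for $n=4$ \cite{CFFFS,LLWWWW} and for $n\leq 8$ \cite{OAI}.

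For the fractional Laplacian, the planar case is due to Cabr\'e and Sol\`a-Morales \cite{CSM} if $s=1/2$. For general $s$ it is due to Cabr\'e and Sire and, by another method, to Sire and Valdinoci.

\begin{theorem}[\cite{CS,SV}]\label{old}
Let $s\in(0,1)$ and $f\in C^{1,\gamma}(\R)$, with $\gamma>\max(0,1-2s)$. Then, bounded stable solutions of $(-\Delta)^su=f(u)$ in $\R^2$ depend on only one variable.
\end{theorem}

Monotone solutions in $\R^3$ were treated by Cabr\'e and Cinti \cite{CC1,CC2} for $s\geq1/2$. For $s<1/2$ and double-well potentials they were treated by Dipierro, Farina, and Valdinoci \cite{DFV}, using the improvement of flatness of \cite{DSV}. Figalli and Serra \cite{FS} classified stable solutions in $\R^3$ for $s=1/2$. These works rely on the extension problem, or on the homogeneity and regularity of the kernel.

Much less is known for general kernels, where the results that we know of are mostly planar. Hamel, Ros-Oton, Sire, and Valdinoci \cite{HRSV} considered kernels with compact support. Ros-Oton and Sire \cite{RS} allowed unbounded supports, but for kernels with the tails in \eqref{ell} their argument requires $s\geq1/2$. Slower tails can be handled by domain variations, as in \cite{CSV,Bu}, at the price of bounds on two derivatives of $K$. The flatness theorem of \cite{DSV} covers a class of homogeneous anisotropic kernels. To our knowledge, under the sole hypothesis \eqref{ell} the conjecture was open in $\R^2$ for $s<1/2$, and in $\R^3$ for every $s$. We settle both cases.

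Our starting point is the idea behind the proof of Theorem~\ref{old} in \cite{CS}. Every directional derivative $w=\partial_eu$ solves the linearized equation. Together with stability and a suitable cutoff $\eta$, this prevents $w$ from changing sign. For \eqref{eq} the idea takes the form
\begin{equation}\label{basic}
\begin{split}
&\iint\eta^2(x)\,w_-(x)w_+(y)K(x-y)\,dx\,dy\\
&\qquad\leq\frac12\iint w_-(x)w_-(y)\{\eta(x)-\eta(y)\}^2K(x-y)\,dx\,dy,
\end{split}
\end{equation}
where $w_\pm=\max(\pm w,0)$. Inequalities of this kind appear in \cite{HRSV,RS}. There are two obstacles to using \eqref{basic}, and the new points of this paper are the ways around them.

First, one would like to bound the right-hand side by the energy of $u$, moving the derivatives from $u$ to the kernel. This is impossible if $K$ is only measurable. We instead replace $K$ by a smooth majorant and $w_-$ by $w$. The error involves only products $w_-(x)w_+(y)$, and it can be absorbed in the left-hand side.

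Second, if $n=3$ and $s<1/2$, the right-hand side for a cutoff at scale $R$ can grow like $R^{1-2s}$, even for a one-dimensional solution. Thus the Liouville argument of \cite{CS} does not close. We use instead that the right-hand side of \eqref{basic} is quadratic in $w_-$, while the left-hand side is linear in it. An iteration then shows that if $w_-$ is small and $w_+$ is not, then $w_-$ vanishes. This replaces the improvement of flatness, and it does not involve $f$.

\begin{rema}
We use both bounds in \eqref{ell}. Hence singular kernels, such as that of $(-\partial_{11})^s+(-\partial_{22})^s$, are not covered. We also make no claim on general stable solutions in $\R^3$ when $s\neq1/2$.
\end{rema}

\section{Results}

From now on, $n\geq2$, $K$ satisfies \eqref{ell}, and $f\in C^{1,\gamma}_{\rm loc}(\R)$ with $\max(0,1-2s)<\gamma<1$. We write
\begin{gather*}
K_0(z)=|z|^{-n-2s},\\
\langle v,\tilde v\rangle=\frac12\iint\{v(x)-v(y)\}\{\tilde v(x)-\tilde v(y)\}K(x-y)\,dx\,dy .
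\end{gather*}
We will use the following linear theory, in which the H\"older norms are global.

\begin{lem}[{\cite{DK}, \cite[Section 2.4]{FR}}]\label{reg}
Let $v\in L^\infty(\R^n)$ solve $Lv=g$ in $\R^n$ in the sense of distributions. If $g$ is bounded, then $v\in C^\alpha(\R^n)$ for all $\alpha<2s$. If $g\in C^\alpha(\R^n)$, and $\alpha>0$ and $\alpha+2s$ are not integers, then $v\in C^{\alpha+2s}(\R^n)$. If $g=0$, then $v$ is constant.
\end{lem}

By iteration, a bounded solution $u$ of \eqref{eq} belongs to $C^\alpha(\R^n)$ for every $\alpha<1+\gamma+2s$. In particular $\nabla u$ and $D^2u$ are bounded, and each $w=\partial_eu$ satisfies pointwise
\begin{equation}\label{lin}
Lw=f'(u)w\quad\text{in }\R^n.
\end{equation}

\begin{defi}
Let $u$ be a bounded solution of \eqref{eq}.

a) It is \emph{stable} if $\int f'(u)\xi^2\leq\langle\xi,\xi\rangle$ for all $\xi\in C^\infty_c(\R^n)$. By density, this then holds for all $\xi\in H^1(\R^n)$.

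b) It is \emph{one-dimensional} if $u(x)=u_0(x\cdot\nu)$ for some unit vector $\nu$ and some function $u_0$ of one variable.

c) A \emph{blow-down} of $u$ is a limit in $L^1_{\rm loc}(\R^n)$ of $u(R_j\,\cdot)$, for some sequence $R_j\to\infty$.
\end{defi}

As in \cite{CS}, a solution with $\varphi=\partial_nu>0$ is stable. Indeed, testing \eqref{lin} with $\xi^2/\varphi$ gives $\int f'(u)\xi^2=\langle\varphi,\xi^2/\varphi\rangle\leq\langle\xi,\xi\rangle$.

\subsection{Symmetry in dimensions two and three}
The following is our main result. It makes no assumption on the limits of $u$ at infinity.

\begin{theorem}\label{main}
Let $n=3$ and $s\in(0,1)$. Let $u$ be a bounded solution of \eqref{eq} with $\partial_3u>0$ in $\R^3$.

Then, $u$ is one-dimensional.
\end{theorem}

The next theorem extends Theorem~\ref{old}, and the classification of stable solutions in \cite{FS}, to all kernels satisfying \eqref{ell}.

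\begin{theorem}\label{stable}
Let $u$ be a bounded stable solution of \eqref{eq}. Assume either that $n=2$ and $s\in(0,1)$, or that $n=3$ and $s=1/2$.

Then, $u$ is one-dimensional, and its profile $u_0$ is monotone.
\end{theorem}

\subsection{Stable solutions in every dimension}
Theorems~\ref{main} and~\ref{stable} rest on two criteria, valid for all $n$. The first one involves the energy
$$
E(R)=\sup_{x_0\in\R^n}\int_{B_R(x_0)}\int_{B_R}\{u(x+z)-u(x)\}^2K_0(z)\,dz\,dx .
$$
The logarithm in its statement is the one allowed by Moschini \cite{Mo} for local equations.

\begin{theorem}\label{energy}
Let $s\in(0,1)$, and let $u$ be a bounded stable solution of \eqref{eq}. Assume that $E(R)\leq CR^2\log R$ for all $R\geq2$.

Then, $u$ is one-dimensional, and its profile is monotone.
\end{theorem}

The second criterion concerns $s<1/2$.

\begin{theorem}\label{blow}
Let $s\in(0,1/2)$, and let $u$ be a bounded stable solution of \eqref{eq}. Then:

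{\rm a)} There is a constant $C$, depending only on $n$, $s$, $\lambda$, and $\Lambda$, such that
$$
\int_{B_R(x_0)}|\nabla u|\leq C\|u\|_{L^\infty}R^{n-1}\quad\text{for all $x_0\in\R^n$ and $R>0$.}
$$
In particular, $u$ has blow-downs, and they belong to $BV_{\rm loc}(\R^n)$.

{\rm b)} If some blow-down $U$ satisfies $\partial_eU\geq0$ and $\partial_eU\not\equiv0$ for some direction $e$, then $u$ is one-dimensional.
\end{theorem}

Estimates as in part a) were first proved by Cinti, Serra, and Valdinoci \cite{CSV} for stable sets and twice differentiable kernels. Cabr\'e, Cinti, and Serra \cite{CCS} proved them for the fractional Allen--Cahn equation.

\begin{rema}
Part b) applies when one blow-down takes two different constant values on complementary half-spaces. For stable solutions, it therefore gives the conclusion of the flatness theorem of \cite{DSV} for all kernels \eqref{ell} and all $f$. Flatness is not needed, though. It suffices that $\partial_nu>0$ and that, for some $A>0$ and $t_1<t_2$,
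$$
u\leq t_1\ \text{ in }\{x_n<-A(1+|x'|)\},\qquad
u\geq t_2\ \text{ in }\{x_n>A(1+|x'|)\}.
$$
\end{rema}

\subsection{Outline of the paper}
Section~3 contains the proof of \eqref{basic} and the absorption argument. In section~4 we deduce Theorems~\ref{energy}, \ref{stable}, and \ref{blow}~a). The iteration that leads to Theorem~\ref{blow}~b) is carried out in section~5. Section~6 concerns monotone solutions in $\R^3$ and establishes Theorem~\ref{main}.

\section{Sign changes of the derivatives of a stable solution}

In this section $u$ is a nonconstant bounded stable solution, $e$ is a unit vector, and $w=\partial_eu$. Constants depend only on $n$, $s$, $\lambda$, and $\Lambda$. We fix, for the rest of the paper, a function $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_1$.

We will often translate and rescale. Note that $u(x_0+R\,\cdot)$ is a stable solution for the nonlinearity $R^{2s}f$ and the kernel $R^{n+2s}K(R\,\cdot)$, which satisfies \eqref{ell} with the same constants.

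\begin{lem}\label{lembasic}
Inequality \eqref{basic} holds for every bounded Lipschitz function $\eta\in H^1(\R^n)$.
\end{lem}

\begin{proof}
Since $w$ is bounded and Lipschitz, $\xi=w_-\eta$ belongs to $H^1(\R^n)$ and $w_-\eta^2$ belongs to $W^{1,1}(\R^n)$. Hence all the integrals below converge. Expanding the square, we find
$$
\langle\xi,\xi\rangle=\langle w_-,w_-\eta^2\rangle
+\frac12\iint w_-(x)w_-(y)\{\eta(x)-\eta(y)\}^2K(x-y).
$$
Using $w_-=w_+-w$, $w_+w_-=0$, and \eqref{lin}, we have
$$
\langle w_-,w_-\eta^2\rangle=-\iint\eta^2(x)w_-(x)w_+(y)K(x-y)+\int f'(u)\xi^2 .
$$
The stability of $u$ now gives \eqref{basic}.
\end{proof}

The following lemma bounds the right-hand side of \eqref{basic} by the energy, without differentiating $K$. Set
$$
\rho_R(x)=\Big(1+\frac{|x|^2}{R^2}\Big)^{-\frac{n+s}2},\qquad
J_R(z)=\min\Big\{\frac{|z|^2}{R^2},\frac{|z|^s}{R^s}\Big\}K_0(z).
$$

\begin{lem}\label{absorb}
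For every $R>0$,
$$
\iint\rho_R(x)|w(x)|\,|w(y)|J_R(x-y)\,dx\,dy\leq CR^{-2}E(R).
$$
\end{lem}

\begin{proof}
By scaling we may take $R=1$. We drop the subscripts and call $I$ the left-hand side. It is finite, since $w$ is bounded and $\rho$ and $J$ are integrable. Let
$$
A=\iint\rho(x)\{w_-(x)w_+(y)+w_+(x)w_-(y)\}K_0(x-y).
$$

\smallskip
{\it Step}~1. The function $\eta=\rho^{1/2}$ belongs to $H^1(\R^n)$ and satisfies
$$
\{\eta(x)-\eta(y)\}^2\leq C\min\{|x-y|^2,1\}\{\rho(x)+\rho(y)\}.
$$
Applying Lemma~\ref{lembasic} to $w$ and to $-w$, we obtain
\begin{equation}\label{AI}
A\leq CI.
\end{equation}

{\it Step}~2. For $\theta\in(0,1/2)$, define
$$
\Gamma(z)=\theta^{-2}|z|^2K_0(z)\zeta(z/\theta).
$$
We claim that, with $C$ independent of $\theta$,
\begin{equation}\label{short}
I\leq C\theta^{2s}\iint\rho(x)|w(x)|\,|w(y)|\Gamma(x-y).
\end{equation}
In $B_\theta$ we have $J=\theta^2\Gamma\leq\theta^{2s}\Gamma$. This takes care of the region $|x-y|\leq\theta$.

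If $|x-y|>\theta$, then $\rho(x)J(x-y)\leq C\rho(\bar x)J(\bar x-\bar y)$ for all $\bar x\in B_{\theta/4}(x)$ and $\bar y\in B_{\theta/4}(y)$. Let $m(x)$ be the average of $|w|$ in $B_{\theta/4}(x)$. Averaging in $\bar x$ and $\bar y$, we see that this region contributes to $I$ at most
$$
C\iint\rho(x)m(x)m(y)J(x-y)\leq C\int m^2\,(\rho+\rho*J)\leq C\int\rho\,m^2 .
$$
Here we used $2m(x)m(y)\leq m^2(x)+m^2(y)$. We also used $\rho*J\leq C\rho$, which holds because $J$ is integrable and $J\leq C\rho$ outside $B_1$. Finally,
$$
\int\rho\,m^2\leq C\theta^{-n}\iint_{|x-y|\leq\theta}\rho(x)|w(x)|\,|w(y)| ,
$$
and $\theta^{-n}\leq\theta^{2s}\Gamma$ in $B_\theta$ since $n+2s>2$. This proves \eqref{short}.

\smallskip
{\it Step}~3. We have $\Gamma\leq4K_0$ and
$$
|w(x)|\,|w(y)|=w(x)w(y)+2\{w_-(x)w_+(y)+w_+(x)w_-(y)\}.
$$
Thus \eqref{AI} and \eqref{short} give $I\leq C\theta^{2s}(S+CI)$, where
$$
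S=\iint\rho(x)w(x)w(y)\Gamma(x-y).
$$
We fix $\theta$ small enough to absorb the last term, and deduce $I\leq C|S|$.

Now, $-2w(x)w(y)$ is the mixed derivative of $\{u(x)-u(y)\}^2$, taken in the direction $e$ in both variables. Integrating by parts twice,
$$
S=\frac12\iint\{u(x)-u(y)\}^2
\big\{\rho(x)\partial_{ee}\Gamma(x-y)+\partial_e\rho(x)\partial_e\Gamma(x-y)\big\}.
$$
To justify this, replace $\Gamma$ by $\Gamma\{1-\zeta(\cdot/\eps)\}$ and let $\eps\to0$. The first and second derivatives of these kernels are bounded by $CK_0\mathbf 1_{B_1}$ uniformly in $\eps$, and the contribution of $\{|x-y|<2\eps\}$ tends to zero since $u$ is Lipschitz. As $|\nabla\rho|\leq C\rho$, we conclude that
$$
|S|\leq C\iint_{|x-y|<1}\rho(x)\{u(x)-u(y)\}^2K_0(x-y)\leq CE(1).
$$
In the last step we covered $\R^n$ by unit balls and used that $\rho$ is integrable.
\end{proof}

We measure the sign changes of the derivatives of $u$ by
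$$
D(R)=\sup_{x_0\in\R^n,\ |e|=1}\int_{B_R(x_0)}\int_{\R^n}
(\partial_eu)_-(x)\,(\partial_eu)_+(y)K_0(x-y)\,dy\,dx .
$$

\begin{propo}\label{defect}
Let $R>0$, let $N\geq0$ be an integer, and set $R_i=2^iR$. Then,
$$
D(R)\leq C\Big(\sum_{i=0}^N\frac{R_i^2}{E(R_i)}\Big)^{-1}.
$$
\end{propo}

\begin{proof}
We may take $x_0=0$. Let $\eta_i=\zeta(\cdot/R_i)$ and $\eta=\sum_{i=0}^Na_i\eta_i$, where $a_i\geq0$ and $\sum a_i=1$. Then $\eta=1$ in $B_R$.

Suppose that $|x|\leq|y|$. We can have $\eta_i(x)\neq\eta_i(y)$ only if $|x|<2R_i$ and $|y|>R_i$. The sum of $(R_i/|y|)^s$ over these indices is at most $C$, and for them $|y|/R_i\leq2+|x-y|/R_i$. Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
\{\eta(x)-\eta(y)\}^2K_0(x-y)
&\leq C\sum_ia_i^2\{\eta_i(x)-\eta_i(y)\}^2\Big(\frac{|y|}{R_i}\Big)^sK_0(x-y)\\
&\leq C\sum_ia_i^2\rho_{R_i}(x)J_{R_i}(x-y).
\end{align*}
The integrand on the right-hand side of \eqref{basic} is symmetric in $x$ and $y$. Therefore, Lemmas~\ref{lembasic} and~\ref{absorb} give $D(R)\leq C\sum a_i^2R_i^{-2}E(R_i)$. It remains to choose $a_i$ proportional to $R_i^2/E(R_i)$.
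\end{proof}

\section{Stable solutions in $\R^2$ and $\R^3$.\\ Proof of Theorems~\ref{energy}, \ref{stable}, and \ref{blow} {\rm a)}}

Constant solutions require no proof, and we exclude them. We start with an elementary fact.

\begin{lem}\label{sign}
Let $U\in L^\infty(\R^n)$. Assume that, for every $e$, either $\partial_eU\geq0$ or $\partial_eU\leq0$ in the sense of distributions. Then, $U(x)=U_0(x\cdot\nu)$ a.e., for some unit vector $\nu$ and some monotone function $U_0$.
\end{lem}

\begin{proof}
The set $\{e:\partial_eU\geq0\}$ is a closed convex cone. If it is $\R^n$, then $U$ is constant. Otherwise it is contained in some half-space $\{e\cdot\nu\geq0\}$. By hypothesis it then contains $\{e\cdot\nu>0\}$, and hence also its closure. Thus $\partial_\nu U\geq0$, and $\partial_eU=0$ for all $e\perp\nu$.
\end{proof}

\noindent{\it Proof of Theorem}~\ref{energy}.
The series $\sum_iR_i^2/E(R_i)$ diverges. By Proposition~\ref{defect}, $D(R)=0$ for all $R$. Hence no derivative $\partial_eu$ changes sign, and Lemma~\ref{sign} applies.
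\hfill\qed
\medskip

To estimate $E$, we follow \cite{CSV} and introduce
$$
M(R)=\sup_{x_0\in\R^n}\int_{B_R(x_0)}|\nabla u| .
$$

\begin{lem}\label{ME}
Let $u$ be a bounded solution, and $\omega(z)=\sup_x|u(x+z)-u(x)|$. Then, for every $R>0$,
\begin{align}
M(R)^2&\leq C\|u\|_{L^\infty}^2R^{2n-2}+CR^{n+2s}D(R),\label{MD}\\
E(R)&\leq CM(R)\int_{B_R}|z|\,\omega(z)K_0(z)\,dz,\label{EM}
\end{align}
where $C$ depends only on $n$ and $s$.
\end{lem}

\begin{proof}
If $B$ is a ball of radius $R$ and $w=\partial_eu$, then
$$
\Big(\int_B|w|\Big)^2=\Big(\int_Bw\Big)^2+4\int_Bw_-\int_Bw_+ .
$$
The divergence theorem bounds the first term on the right. The second is at most $4(2R)^{n+2s}D(R)$. This gives \eqref{MD}. To prove \eqref{EM}, note that for $|z|\leq R$,
\[
\int_B|u(x+z)-u(x)|\,dx\leq|z|M(2R)\leq C|z|M(R).\qedhere
\]
\end{proof}

\noindent{\it Proof of Theorem}~\ref{blow} a).
We may assume $\|u\|_{L^\infty}\leq1$, multiplying $u$ by a constant and changing $f$ accordingly. Since $s<1/2$ and $\omega\leq2$, \eqref{EM} gives $E(R)\leq CM(R)R^{1-2s}$. By \eqref{MD} and Proposition~\ref{defect} with $N=0$,
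$$
M(R)^2\leq CR^{2n-2}+CR^{n-1}M(R).
$$
As $M(R)$ is finite, $M(R)\leq CR^{n-1}$. We record that, as a consequence,
\begin{equation}\label{Dsmall}
D(R)\leq CR^{n-2-2s}\quad\text{if $s<1/2$ and $|u|\leq1$.}
\end{equation}
\hfill\qed
\medskip

\noindent{\it Proof of Theorem}~\ref{stable}.
Here constants may depend on $u$. We have $\omega(z)\leq C\min\{|z|,1\}$, and thus $E(R)\leq CR^n$. When $n=2$, Theorem~\ref{energy} applies directly.

Let $n=3$ and $s=1/2$. We argue in the spirit of \cite{FS}. For $k\geq1$, set
$$
m_k=1+\max_{1\leq i\leq k}4^{-i}M(2^i).
$$
By \eqref{EM}, $E(2^i)\leq Ci\,M(2^i)$ for $i\geq1$. Hence \eqref{MD} and Proposition~\ref{defect} with $N=0$ give $m_k\leq Ck$. Next, we use the proposition with $R=2^k$ and $N=k$, and obtain
$$
D(2^k)\leq C\Big(\sum_{i=k}^{2k}\frac1{i\,m_i}\Big)^{-1}\leq Cm_{2k}.
$$
By \eqref{MD}, $m_k^2\leq C_1m_{2k}$ for some $C_1\geq1$ independent of $k$. Iterating,
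$$
m_k\leq C_1(m_{2^jk})^{1/2^j}\leq C_1(C2^jk)^{1/2^j}\quad\text{for all }j\geq1.
$$
Letting $j\to\infty$, we get $m_k\leq C_1$. Therefore $E(R)\leq CR^2\log R$ for $R\geq2$, and Theorem~\ref{energy} applies.
\hfill\qed

\section{Monotonicity and blow-downs.\\ Proof of Theorem~\ref{blow} {\rm b)}}

Throughout this section $s<1/2$. We fix $n$, $s$, $\lambda$, and $\Lambda$, and constants depend only on them. Let $\mathcal S$ be the set of all stable solutions with $|u|\leq1$, for all admissible $K$ and $f$. Let $\overline{\mathcal S}$ be its closure in $L^1_{\rm loc}(\R^n)$. Both sets are invariant under translations and dilations. By Theorem~\ref{blow}~a), $\overline{\mathcal S}$ is compact.

The next lemma states that an almost monotone stable solution is monotone. Its proof is an iteration of De Giorgi type, but it needs neither truncations nor a Sobolev inequality.

\begin{lem}\label{almost}
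For every $p>0$ there exists $\eps>0$ with the following property. Let $u\in\mathcal S$, $|e|=1$, and $w=\partial_eu$. If
$$
\int_{B_1}w_+\geq p\quad\text{and}\quad
\int_{\R^n}\frac{w_-(y)}{(1+|y|)^{n+2s}}\,dy\leq\eps,
$$
then $w\geq0$ in $B_1$.
\end{lem}

\begin{proof}
Fix $x_0\in B_1$. For $j\geq0$, set
$$
r_j=4^{-j},\qquad B^j=B_{r_j}(x_0),\qquad a_j=\int_{B^j}w_- .
$$
We use \eqref{basic} with $\eta=\zeta((\cdot-x_0)/r_{j+1})$. This function equals $1$ in $B^{j+1}$ and is supported in $B_{r_j/2}(x_0)$.

Restricting $y$ to $B_1$, we see that the left-hand side of \eqref{basic} is at least $c\,p\int\eta^2w_-$, with $c>0$.

On the right-hand side, consider first the pairs with $x,y\in B^j$. By Theorem~\ref{blow}~a) and a dyadic decomposition, for all $x$ and all $r>0$,
$$
\int_{B^j}w_-(y)|x-y|^{2-n-2s}\,dy\leq Cr^{1-2s}+r^{2-n-2s}a_j .
$$
This is where $s<1/2$ is used. Take $r=a_j^{1/(n-1)}$, the case $a_j=0$ being trivial. We find that these pairs contribute at most
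$$
Cr_j^{-2}a_j^{1+\kappa},\qquad\text{where }\kappa=\frac{1-2s}{n-1}>0 .
$$
The remaining pairs contribute at most $T_j\int\eta^2w_-$, where
$$
T_j=C\int_{\R^n\setminus B^j}\frac{w_-(y)\,dy}{|y-x_0|^{n+2s}}
\leq C\Big(\eps+\sum_{i<j}r_{i+1}^{-n-2s}a_i\Big).
$$
Therefore,
\begin{equation}\label{iter}
a_{j+1}\leq Cp^{-1}16^ja_j^{1+\kappa}\quad\text{whenever }T_j\leq cp/2 .
\end{equation}

Fix $b\geq2\cdot4^{n+2s}$ such that $b^\kappa\geq16$, and let $\delta=3^{n+2s}\eps$. We claim that, if $\eps$ is small enough depending on $p$, then $a_j\leq\delta b^{-j}$ for all $j$. This is true for $j=0$. If it is true up to $j$, then $T_j\leq C\delta\leq cp/2$, and \eqref{iter} gives
$$
a_{j+1}\leq Cp^{-1}\delta^{1+\kappa}b^{-j}\leq\delta b^{-j-1}.
$$
The claim is proved. Since $b>4^n$, the averages of $w_-$ in $B^j$ tend to zero. By continuity, $w_-(x_0)=0$.
\end{proof}

We now pass to the limit in \eqref{Dsmall}.

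\begin{lem}\label{limits}
Let $u_j\in\mathcal S$ converge to $U$ in $L^1_{\rm loc}(\R^n)$.

{\rm a)} If $\partial_eU\geq0$, then $(\partial_eu_j)_-\to0$ in $L^1_{\rm loc}(\R^n)$.

{\rm b)} If $n=3$ and $\partial_3U=0$, then $U(x)=U_0(x\cdot\nu)$ a.e., for some unit vector $\nu$ and some monotone function $U_0$.
\end{lem}

\begin{proof}
Fix a unit vector $e$. From any subsequence we can extract a further one along which $(\partial_eu_j)_\pm$ converge weakly to nonnegative Radon measures $\alpha_\pm$. Their difference is $\partial_eU$, and hence $\alpha_\pm\geq(\partial_eU)_\pm$. By \eqref{Dsmall} and lower semicontinuity,
\begin{equation}\label{alpha}
\iint_{B_R\times B_R}K_0(x-y)\,d\alpha_-(x)\,d\alpha_+(y)\leq CR^{n-2-2s}
\quad\text{for all }R>0,
\end{equation}
where $K_0(0)=+\infty$.

a) Here $\alpha_+\geq\alpha_-$. Divide a unit cube $Q$ into $k^n$ equal cubes $Q_i$. Then,
\begin{align*}
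\iint_{Q\times Q}K_0(x-y)\,d\alpha_-(x)\,d\alpha_+(y)
&\geq c\,k^{n+2s}\sum_i\alpha_-(Q_i)^2\\
&\geq c\,k^{2s}\alpha_-(Q)^2 .
\end{align*}
The left-hand side is finite, by \eqref{alpha}. Letting $k\to\infty$, we find $\alpha_-=0$, and a) follows.

b) Now $(\partial_eU)_\pm=\beta_\pm\otimes dx_3$ for some measures $\beta_\pm$ in $\R^2$. Let $B'_r$ be the disc of radius $r$ in $\R^2$, and let $R>4r$. In \eqref{alpha} we keep only the pairs with $x',y'\in B_r'$, $|x_3|<R/2$, and $|x_3-y_3|<r$. We obtain
$$
R\,\beta_-(B'_r)\,\beta_+(B'_r)\leq C_rR^{1-2s}.
$$
Letting $R\to\infty$, and then $r\to\infty$, we see that $\beta_-=0$ or $\beta_+=0$. As $e$ is arbitrary, Lemma~\ref{sign} applies.
\end{proof}

\noindent{\it Proof of Theorem}~\ref{blow} b).
We may assume that $u\in\mathcal S$. Let $U$ be the limit of $u_j=u(R_j\,\cdot)$, and consider
$$
\mathcal C=\{e\in\R^n:\partial_eu\geq0\text{ in }\R^n\},\qquad
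Z=\{e\in\R^n:\partial_eU=0\}.
$$
The set $\mathcal C$ is a closed cone, and $Z$ is a linear subspace. We claim that
\begin{equation}\label{claim}
\text{if $\partial_eU\geq0$ and $e\notin Z$, then $e$ is an interior point of $\mathcal C$.}
\end{equation}

Indeed, let $|e|=1$. Multiplying all the $R_j$ by a fixed constant, we may assume that $3p:=\partial_eU(B_1)$ is positive. Then $\int_{B_1}(\partial_eu_j)_+\geq2p$ for $j$ large. By Lemma~\ref{limits}~a), and using Theorem~\ref{blow}~a) to control the tails,
$$
\int_{\R^n}\frac{(\partial_eu_j)_-}{(1+|y|)^{n+2s}}\,dy\longrightarrow0 .
$$
If $e$ is replaced by another unit vector $e'$, both integrals change by at most $C|e-e'|$, again by Theorem~\ref{blow}~a). Thus, for $e'$ close to $e$ and all large $j$, Lemma~\ref{almost} gives $\partial_{e'}u_j\geq0$ in $B_1$. That is, $\partial_{e'}u\geq0$ in $B_{R_j}$. Letting $j\to\infty$, we obtain \eqref{claim}.

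Every $e\in\mathcal C$ satisfies $\partial_eU\geq0$. Hence, by \eqref{claim}, $\partial\mathcal C\subset Z$. Let $e_0$ be the direction in the statement. Then $e_0\in\mathcal C\setminus Z$, while $-e_0\notin\mathcal C$. The connected component of $\R^n\setminus Z$ that contains $e_0$ does not meet $\partial\mathcal C$. It is therefore contained in $\mathcal C$, and it does not contain $-e_0$. It follows that $Z$ is a hyperplane and that $\mathcal C$ contains a closed half-space bounded by $Z$. Consequently, $\partial_eu=0$ for all $e\in Z$.
\hfill\qed

\section{Monotone solutions in $\R^3$.\\ Proof of Theorem~\ref{main}}

Let $u$ be as in Theorem~\ref{main}, and recall that it is stable. In this section constants may depend on $u$ and $f$. We denote by $\overline u$ and $\underline u$ the limits of $u$ as $x_3\to+\infty$ and as $x_3\to-\infty$.

\begin{lem}\label{ends}
The functions $\overline u$ and $\underline u$ are one-dimensional solutions of \eqref{eq} with monotone profiles.
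\end{lem}

\begin{proof}
The translates $u(\cdot+he_3)$ converge to $\overline u$ in $C^2_{\rm loc}$ as $h\to+\infty$. Thus $\overline u$ is a stable solution in $\R^3$ which does not depend on $x_3$. It solves \eqref{eq} in $\R^2$ for the kernel $K'(z')=\int_\R K(z',z_3)\,dz_3$, which satisfies \eqref{ell} in $\R^2$ with other constants.

Let $\xi\in C_c^\infty(\R^2)$, and let $\psi\in C_c^\infty(\R)$ have $L^2$ norm one. We test the stability of $\overline u$ with $\xi(x')R^{-1/2}\psi(x_3/R)$ and let $R\to\infty$. By dominated convergence, $\overline u$ is stable in $\R^2$ for the kernel $K'$. Hence Theorem~\ref{stable} applies. The same argument works for $\underline u$.
\end{proof}

For $s>1/2$ we need an energy estimate. We obtain it by sliding, as in \cite{AC,AAC}. Part b) below is a form of the minimality of monotone solutions; see \cite{CS}, and \cite{CEF} for a proof by calibration. Let $G'=-f$ and $\zeta_R=\zeta((\cdot-x_0)/R)$, and define
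$$
F(v)=\int\zeta_R(x)\Big\{\frac14\int\{v(x)-v(y)\}^2K(x-y)\,dy+G(v(x))\Big\}dx .
$$

\begin{lem}\label{slide}
Let $s>1/2$. Let $v$ be a bounded solution of \eqref{eq} with $\partial_ev\geq0$, and let $v^\pm=\lim_{\tau\to\pm\infty}v(\cdot+\tau e)$. Then, with $C$ independent of $R$ and $x_0$:

{\rm a)} $|F(v)-F(v^\pm)|\leq CR^{n-1}$.

{\rm b)} If $t$ is a constant and $v^-\leq t\leq v^+$ in $\R^n$, then $F(v)\leq F(t)+CR^{n-1}$.
\end{lem}

\begin{proof}
Define $L_\eps$ and $F_\eps$ as $L$ and $F$, but with the kernel $K_\eps=K\mathbf 1_{\{|z|>\eps\}}$. Since $D^2v$ is bounded, $L_\eps v\to f(v)$ uniformly as $\eps\to0$.

Let $(v_\tau)_{\tau\geq0}$ be a path with $v_0=v$ which is bounded, Lipschitz in $(x,\tau)$, and monotone in $\tau$ for each $x$. Call $v_\infty$ its limit and $\dot v_\tau$ its derivative in $\tau$. For a.e.\ $\tau$,
\begin{align*}
\frac d{d\tau}F_\eps(v_\tau)
={}&\int\zeta_R\,\dot v_\tau\{L_\eps v_\tau-f(v_\tau)\}\\
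&-\frac12\iint\{\zeta_R(x)-\zeta_R(y)\}\{v_\tau(x)-v_\tau(y)\}\,\dot v_\tau(x)K_\eps(x-y).
\end{align*}
We have $\int_0^\infty|\dot v_\tau(x)|\,d\tau\leq C$ and $\int|\zeta_R(x+z)-\zeta_R(x)|\,dx\leq CR^{n-1}|z|$. Hence the integral in $\tau$ of the last term is bounded in absolute value by
$$
CR^{n-1}\int_{\R^n}|z|\min\{|z|,1\}K_0(z)\,dz\leq CR^{n-1},
$$
since $s>1/2$. Therefore, uniformly in $\eps$,
\begin{equation}\label{path}
F_\eps(v_\infty)-F_\eps(v)
=\int_0^\infty\!\!\int\zeta_R\,\dot v_\tau\{L_\eps v_\tau-f(v_\tau)\}\,dx\,d\tau+O(R^{n-1}).
\end{equation}

To prove a), we take $v_\tau=v(\cdot\pm\tau e)$ and let $\eps\to0$.

To prove b), we take
$$
v_\tau=\max\big\{v(\cdot-\tau e),\,\min\{t,v(\cdot+\tau e)\}\big\}.
$$
This path is admissible, $v_\infty=t$, and $v(\cdot-\tau e)\leq v_\tau\leq v(\cdot+\tau e)$. At a point where $\dot v_\tau(x)>0$ we have $v_\tau(x)=v(x+\tau e)$, and thus
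$$
L_\eps v_\tau(x)\geq L_\eps v(x+\tau e)=f(v_\tau(x))+o(1).
$$
Where $\dot v_\tau(x)<0$ we have $v_\tau(x)=v(x-\tau e)$, and the opposite inequality holds. Hence the double integral in \eqref{path} is bounded below by a quantity that tends to zero with $\eps$. This gives b).
\end{proof}

For $s<1/2$ we need to know that blow-downs are not constant. Density estimates for double-well potentials are not available here, since $f$ is arbitrary. We use monotonicity instead.

\begin{lem}\label{dens}
Let $s<1/2$. Then, no blow-down of $u$ is constant.
\end{lem}

\begin{proof}
We may assume that $u\in\mathcal S$. There exists $t_0\in(\inf u,\sup u)$ with $f(t_0)\neq0$. Otherwise $Lu=0$, and $u$ would be constant by Lemma~\ref{reg}.

\smallskip
{\it Step}~1. Let $u_j=u(x_j+\ell_j\,\cdot)$ converge to $U$ in $L^1_{\rm loc}$, with $\ell_j\to\infty$. We have $L_ju_j=\ell_j^{2s}f(u_j)$, for operators $L_j$ satisfying \eqref{ell}. For each $\xi\in C_c^\infty(\R^3)$, the functions $L_j\xi$ are bounded in $L^1(\R^3)$. Hence $\int f(u_j)\xi\to0$, that is, $f(U)=0$ a.e. In particular $U\neq t_0$ a.e., and therefore
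\begin{equation}\label{ind}
\mathbf 1_{\{u_j>t_0\}}\to\mathbf 1_{\{U>t_0\}}\quad\text{and}\quad
\mathbf 1_{\{u_j<t_0\}}\to\mathbf 1_{\{U<t_0\}}\quad\text{in }L^1_{\rm loc}.
\end{equation}

{\it Step}~2. Let $\vartheta(x,\ell)=|\{u>t_0\}\cap B_\ell(x)|/|B_\ell|$, which is nondecreasing in $x_3$. We claim that there exists $H\geq1$ such that, for all $x\in\R^3$ and $\ell\geq H$,
\begin{equation}\label{grow}
\vartheta(x,\ell)\geq1/4\quad\Longrightarrow\quad
\vartheta(x+H\ell e_3,2\ell)\geq1/4 .
\end{equation}

Suppose not. Then there are points $x_j$ and radii $\ell_j\geq j$ such that $\vartheta(x_j,\ell_j)\geq1/4$ and $\vartheta(x_j+h\ell_je_3,2\ell_j)<1/4$ for all $h\leq j$. A subsequence of $u(x_j+\ell_j\,\cdot)$ converges to some $U\in\overline{\mathcal S}$, nondecreasing in $x_3$. By \eqref{ind}, the set $\{U>t_0\}$ fills at least a quarter of $B_1$, and at most a quarter of $B_2(he_3)$ for every $h$.

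The function $\overline U=\lim_{h\to+\infty}U(\cdot+he_3)$ belongs to $\overline{\mathcal S}$ and does not depend on $x_3$. By monotone convergence, $\{\overline U>t_0\}$ fills at least a quarter of $B_1$ and at most a quarter of $B_2$. By Lemma~\ref{limits}~b), this set agrees a.e.\ with a half-space. This is a contradiction, since a half-space that fills at least a quarter of $B_1$ fills strictly more than a quarter of $B_2$.

\smallskip
{\it Step}~3. We have $\sup\overline u=\sup u>t_0$. By Lemma~\ref{ends}, $\overline u>t_0$ in a half-space. Taking a ball of radius $H$ in it and moving the ball upwards, we find $x_0$ with $\vartheta(x_0,H)\geq1/4$. Iterating \eqref{grow},
$$
\vartheta\big(x_0+(2^k-1)H^2e_3,\,2^kH\big)\geq1/4\quad\text{for all }k\geq0.
$$
Hence $|\{u>t_0\}\cap B_R|\geq cR^3$ for all large $R$, with $c>0$. The same argument, applied to the monotone solution $-u(-x)$ for the nonlinearity $-f(-\,\cdot)$, gives $|\{u<t_0\}\cap B_R|\geq cR^3$. By \eqref{ind}, every blow-down takes values above and below $t_0$ on sets of positive measure.
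\end{proof}

\noindent{\it Proof of Theorem}~\ref{main}.
If $s=1/2$, the result is contained in Theorem~\ref{stable}. Two cases remain.

\smallskip
{\it Case}~1. Suppose that $s>1/2$. Let $t_*$ be a minimum point of $G$ in $[\inf u,\sup u]$, and normalize $G(t_*)=0$. We claim that $F(u)\leq CR^2$, uniformly in $x_0$.

If $\underline u\leq t_*\leq\overline u$ in $\R^3$, this is Lemma~\ref{slide}~b). Assume next that $\overline u<t_*$ at some point, so that $\inf\overline u<t_*\leq\sup\overline u$. By Lemma~\ref{ends}, $\overline u$ is monotone in a direction along which its limits are the constants $\inf\overline u$ and $\sup\overline u$. Thus Lemma~\ref{slide}~b), applied to $\overline u$, gives $F(\overline u)\leq CR^2$. Then Lemma~\ref{slide}~a), applied to $u$, gives the claim. If $\underline u>t_*$ at some point, we argue in the same way with $\underline u$.

Since $G(u)\geq0$, the claim and \eqref{ell} yield $E(R)\leq CR^2$. By Theorem~\ref{energy}, $u$ is one-dimensional.

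\smallskip
{\it Case}~2. Suppose that $s<1/2$, and normalize $u$ so that $u\in\mathcal S$. Let $U$ be a blow-down of $u$. Then $\partial_3U\geq0$. If $\partial_3U\not\equiv0$, Theorem~\ref{blow}~b) applies with $e=e_3$. If $\partial_3U\equiv0$, Lemma~\ref{limits}~b) gives $U=U_0(x\cdot\nu)$ with $U_0$ monotone, and $U_0$ is not constant by Lemma~\ref{dens}. Theorem~\ref{blow}~b) then applies with $e=\nu$ or $e=-\nu$. In both situations $u$ is one-dimensional.
\hfill\qed

\end{document}
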